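\documentclass[reqno,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ax}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up and non-suitable solutions with slip conditions]{Blow-up,
anomalous dissipation and non-suitable weak solutions to the unforced 3D
Navier-Stokes equations with slip conditions in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

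\begin{abstract}
We construct a bounded domain, smooth except at one boundary point, in which
the three-dimensional Navier-Stokes equations with Navier slip conditions and
no external force are locally well-posed, and yet a smooth datum blows up in
finite time. In the same domain the energy inequality can be strict, the limit
of the Galerkin method depends on the basis, a nonzero solution with finite
energy starts from rest, and some Leray-Hopf solution is not suitable up to the
boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded open set with boundary $\Gamma$. We study
the motion of an incompressible fluid of viscosity one, subject to no force,
\begin{equation}\label{eq:nse}
\begin{aligned}
\partial_tu-2\dive\D u+(u\cdot\nabla)\,u+\nabla p&=0&&\text{in }\Omega\times(0,T),\\
\dive u&=0&&\text{in }\Omega\times(0,T),
\end{aligned}
\end{equation}
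where $\D u=\frac12(\nabla u+\nabla u^T)$. The fluid slips on the wall without
friction, that is
\begin{equation}\label{eq:bc}
u\cdot\nn=0,\qquad \nn\cdot\D u\cdot\tau=0\qquad\text{on }\Gamma\times(0,T),
\end{equation}
for the unit normal $\nn$ and all tangent vectors $\tau$, and it starts from
\begin{equation}\label{eq:id}
u(\cdot,0)=u_0\qquad\text{in }\Omega.
\end{equation}
For regular solutions the quantity
\begin{equation}\label{eq:E}
\E(t)=\frac12\|u(t)\|_2^2+2\int_0^t\|\D u\|_2^2\,ds
\end{equation}
is constant. The methods of Leray~\cite{Ler} and Hopf~\cite{Hop} give global
weak solutions with $\E(t)\le\E(0)$; see~\cite{BMR} for the slip condition. They
do not tell whether these solutions stay regular, whether $\E$ is constant, or
whether two approximation methods select the same solution. Nor do they tell
whether every such solution is \emph{suitable}, meaning that
\begin{equation}\label{eq:lei}
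\partial_t\frac{|u|^2}2+\dive\Big(\Big(\frac{|u|^2}2+p\Big)u-2(\D u)u\Big)
+2|\D u|^2\le0 .
\end{equation}
Inequality~\eqref{eq:lei} is the basis of the partial regularity theory of
Caffarelli, Kohn and Nirenberg~\cite{CKN}, and for this reason it has been
checked scheme by scheme. Guermond~\cite{Gue} did so for finite elements.
Berselli and Spirito did so for the Voigt approximation~\cite{BS2} and, for
problem~\eqref{eq:nse}-\eqref{eq:id} in $C^{1,1}$ domains, for an artificial
compressibility method~\cite{BS}. The question for the Galerkin method with a
general basis goes back to Beir\~ao da Veiga~\cite{Bei} and is recalled
in~\cite{BS}.

The known counterexamples change the equations, use a force, leave the energy
class, or start from singular data. Scheffer~\cite{Sch} obtained blow-up for
the Navier-Stokes inequality and Tao~\cite{Tao} for an averaged nonlinearity.
Blow-up driven by a smooth force has recently been announced~\cite{OAI}. The
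non-unique solutions of Buckmaster and Vicol~\cite{BV} are not known to have
finite dissipation, and those of Albritton, Bru\'e and Colombo~\cite{ABC} are
forced. Non-uniqueness of unforced Leray-Hopf solutions in $\R^3$ is the subject
of the preprints~\cite{HWY,HQSZ}; there the initial data are necessarily
singular. We know of no previous example, in any domain, of a real unforced flow
with finite energy that blows up from a smooth datum or that satisfies the
energy inequality strictly.

We show that all four questions have a negative answer
for~\eqref{eq:nse}-\eqref{eq:id} as soon as the boundary is allowed one singular
point. The notions of solution are made precise in Section~\ref{sec:pre}.

\begin{theorem}\label{teo:main}
There exist a bounded connected open set $\Omega\subset\R^3$, whose boundary is
of class $C^\infty$ except at one point $P$, a time $T>0$, and a divergence-free
tangential field $u_0\in C^\infty(\overline\Omega)$ vanishing near $P$, such
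that the Stokes operator has compact resolvent and the following properties
hold.

1) There is $T_0>0$ such that all Leray-Hopf solutions with datum $u_0$ coincide
on $[0,T_0]$, belong to $L^\infty(0,T_0;H^1(\Omega))$, and have $\E$ constant on
$[0,T_0]$.

2) Every Leray-Hopf solution on $[0,T]$ with datum $u_0$ satisfies
\[
\int_0^T\|u(t)\|_{L^3(\Omega)}\,dt=\infty .
\]

3) There are two Leray-Hopf solutions $u^1,u^2$ with datum $u_0$, which are
limits of Galerkin approximations built on two different bases and satisfy the
strong energy inequality, such that
\[
\frac12\|u^1(T)\|_2^2+2\int_0^T\|\D u^1\|_2^2\,dt\le\frac1{100}\|u_0\|_2^2,
\qquad \|u^2(T)\|_2\ge\frac{99}{100}\|u_0\|_2 .
\]

4) There is a weak solution, with finite energy and finite dissipation, such
that $u(0)=0$ and $u(T)\ne0$.

5) There is a Leray-Hopf solution on $[0,2T]$ with datum $u_0$ which is not
suitable up to the boundary.
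\end{theorem}

A variant of the construction bears directly on the question of~\cite{Bei}.

\begin{theorem}\label{teo:gal}
There exist a bounded open set with two components, each smooth except at one
boundary point, a smooth datum, and a Galerkin basis, for which a limit of the
Galerkin approximations is a Leray-Hopf solution that satisfies the strong
energy inequality and is not suitable up to the boundary.
\end{theorem}

\begin{remark}
These phenomena are nonlinear. Fields vanishing near $P$ are dense in the energy
space, so no boundary condition is missing at $P$, and the Stokes flow with
datum $u_0$ stays bounded in $H^1(\Omega)$ on every bounded time interval. The
blow-up also persists under small perturbations of $u_0$
(Remark~\ref{rem:stable}).
\end{remark}

\begin{remark}
The limits of the result are as follows. The domain is not Lipschitz at $P$, and
Korn's inequality fails in it. The energy space is therefore defined, as
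in~\eqref{eq:E}, through $\D u$ and not through $\nabla u$. The proof relies on
the slip condition and says nothing about smooth domains, no-slip walls or
$\R^3$. Inequality~\eqref{eq:lei} is shown to fail for test functions that do
not vanish at the singular point. We make no claim about its interior version,
which is the one considered in~\cite{BS}. Finally, we have not been able to
prove Theorem~\ref{teo:gal} in a connected set.
\end{remark}

The main obstacle is that an energy cascade requires very large Reynolds
numbers, at which the flow is usually out of control. Under~\eqref{eq:bc} there
is an exception: a rigid rotation in a ball dissipates nothing, whatever its
speed. In a slightly deformed ball the angular velocity obeys the equations of
the Euler top. Two balls that communicate through a very small hole in a very
thin wall behave like two gears. Our domain is made of infinite chains of such
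cavities. In each chain, the projections $X_n$ of \emph{any} Leray-Hopf solution
on certain rotations solve, up to very small errors,
\begin{equation}\label{eq:kp}
\dot X_n=\lambda_{n-1}X_{n-1}^2-\lambda_nX_nX_{n+1}-\nu_nX_n ,
\end{equation}
or the same system with the order of the modes reversed, with coefficients that
we prescribe.

System~\eqref{eq:kp} is the dyadic model of Desnyanskii and Novikov~\cite{DN}
and Katz and Pavlovi\'c~\cite{KP}. Its blow-up and anomalous dissipation are
well understood~\cite{KP,Che,CFP,BFM}, and Lemma~\ref{lem:ode} is a perturbed
form of the positivity and flux arguments of those papers. Linear flows in
ellipsoids go back to Poincar\'e~\cite{Poi}, and chains of interacting triplets
were proposed as cascade models by Obukhov~\cite{Obu}. The idea of assembling
quadratic gates into a fluid machine is due to Tao~\cite{Tao}. A singular domain
was used to produce blow-up for the Euler equations in~\cite{EJ}. Our
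contribution is the realization of~\eqref{eq:kp} within the true viscous
equations.

\subsection*{Plan of the paper}
Section~\ref{sec:pre} contains the definitions and three auxiliary lemmas. The
domain is built in Section~\ref{sec:dom}. In Section~\ref{sec:est} we
derive~\eqref{eq:kp} and prove local well-posedness. The two theorems are proved
in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$ and $(\cdot,\cdot)$ for the
scalar product of $L^2(\Omega)$. Suppose that $\Gamma$ is smooth outside a
finite set $\mathcal P$, and let
\[
V=\big\{u\in L^2(\Omega)\cap H^1_{loc}(\overline\Omega\setminus\mathcal P):\
\D u\in L^2(\Omega),\ \dive u=0,\ u\cdot\nn=0\text{ on }\Gamma\setminus\mathcal P\big\},
\]
with $\|u\|_V^2=\|u\|_2^2+2\|\D u\|_2^2$. The space $V_c$ consists of the
elements of $V$ that vanish near $\mathcal P$, and $H$ is the closure of $V$ in
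$L^2(\Omega)$. The Stokes operator $\mathcal A$ is the self-adjoint operator in
$H$ defined by the form $2(\D u,\D\varphi)$ on $V$.

\begin{definition}
A weak solution of~\eqref{eq:nse}-\eqref{eq:id} is a field
$u\in C_w([0,T];H)\cap L^2(0,T;V)$ such that $u(0)=u_0$ and
\begin{equation}\label{eq:weak}
\frac{d}{dt}(u,\varphi)+2(\D u,\D\varphi)=\int_\Omega u\otimes u:\D\varphi\,dx
\qquad\text{in }\mathcal D'(0,T)
\end{equation}
for all $\varphi\in V_c$. It is a Leray-Hopf solution if $\E(t)\le\E(0)$ for all
$t$. It satisfies the strong energy inequality if $\E(t)\le\E(s)$ for almost
every $s$ and all $t\ge s$.
\end{definition}

\begin{definition}
A Leray-Hopf solution is suitable up to the boundary if, for an associated
pressure $p$,
\[
2\iint|\D u|^2\phi\le\iint\frac{|u|^2}2\,\partial_t\phi
+\Big(\Big(\frac{|u|^2}2+p\Big)u-2(\D u)u\Big)\cdot\nabla\phi
\]
for all $0\le\phi\in C_c^\infty(\overline\Omega\times(0,T))$ such that
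$\nabla\phi=0$ near $\mathcal P$.
\end{definition}

We shall only use test functions with $\nabla\phi\equiv0$. Hence the class in
which the pressure is taken plays no role, and all we need is the following
consequence: \emph{for a suitable solution, the analogue of $\E$ on each
component of $\Omega$ is essentially nonincreasing.}

Let $V_M\subset V_c$ be an increasing sequence of finite-dimensional spaces.
Assume that every $\varphi\in V_c$ is the limit in $V$ of fields
$\varphi_M\in V_M$ vanishing in a fixed neighborhood of $\mathcal P$. By the
Gram-Schmidt process, the $V_M$ are spanned by initial segments of one
orthonormal sequence. A Galerkin approximation is a curve $u_M(t)\in V_M$
satisfying~\eqref{eq:weak} for all $\varphi\in V_M$. It exists globally and has
$\E$ constant. Hopf's argument~\cite{Hop} gives the next lemma; the nonlinear
term is only needed away from $\mathcal P$, where the Korn and Sobolev
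inequalities hold.

\begin{lemma}\label{lem:hopf}
Assume that $V_c$ is dense in $V$ and that $V$ is compactly embedded in $H$. If
$u_M(0)\rightharpoonup u_0$ in $H$, then a subsequence of $u_M$ converges
strongly in $L^2(0,T;H)$, weakly in $L^2(0,T;V)$, and weakly in $H$ at every
time, to a weak solution with datum $u_0$. This solution satisfies the strong
energy inequality and $\E(t)\le\limsup_M\frac12\|u_M(0)\|_2^2$.
\end{lemma}

A bounded domain is a John domain with constant $c$ if each point can be joined
to a fixed center by a curve along which the distance from the boundary is at
least $c$ times the length traveled. The Korn inequality~\cite{ADM,DRS} and the
Sobolev-Poincar\'e inequality~\cite{Boj} on such domains give the following
dilation-invariant statement.

\begin{lemma}\label{lem:korn}
If $\mathcal O\subset\R^3$ is a John domain and $v\in H^1(\mathcal O)$, there is
a rigid motion $r(x)=t+\varpi\times x$ such that
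\[
\|v-r\|_{L^6(\mathcal O)}+\|\nabla(v-r)\|_{L^2(\mathcal O)}
\le C\|\D v\|_{L^2(\mathcal O)},
\]
where $C$ depends only on the John constant.
\end{lemma}

Finally, we need a lemma on finite dyadic chains.

\begin{lemma}\label{lem:ode}
Let $\mu_1,\dots,\mu_{J-1}>0$, $\mu_0=\mu_J=0$ and $\beta_i\ge0$. Let
$x=(x_1,\dots,x_J)$ be absolutely continuous on $[0,T]$, with $|x|^2\le2$ and
\[
\dot x_i=\mu_{i-1}x_{i-1}^2-\mu_ix_ix_{i+1}-\beta_ix_i+f_i .
\]
Assume that $x_i(0)\ge-\e_i$ and $\int_0^T|f_i|\le\e_i$, where $\sum_i\e_i\le1$
and $10\,T\mu_i\e_{i+1}\le1$. Then $x_i\ge-3\e_i$ on $[0,T]$,
\begin{equation}\label{eq:odeE}
\Big|\frac12|x(t)|^2+\sum_i\beta_i\int_0^tx_i^2\,ds-\frac12|x(0)|^2\Big|
\le2\sum_i\e_i ,
\end{equation}
and, with an absolute constant $C$,
\begin{equation}\label{eq:odeI}
\mu_i\int_0^Tx_i^2\,dt\le C\Big(1+\sqrt{T(\mu_{i+1}+\beta_{i+1})}\Big)
\qquad\text{for }i<J .
\end{equation}
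\end{lemma}

\begin{proof}
Let $y_i=\max\{-x_i,0\}$. We have $\dot y_J\le|f_J|$, so $y_J\le2\e_J$. If
$y_{i+1}\le3\e_{i+1}$, then $\dot y_i\le3\mu_i\e_{i+1}y_i+|f_i|$, and so
$y_i\le2e^{3/10}\e_i\le3\e_i$. The lower bound follows by backward induction.

Multiplying the $j$-th equation by $x_j$ and summing over $j\le i$, we get
\[
\frac12\frac d{dt}\sum_{j\le i}x_j^2+\sum_{j\le i}\beta_jx_j^2
+\mu_ix_i^2x_{i+1}=\sum_{j\le i}f_jx_j .
\]
For $i=J$ this gives~\eqref{eq:odeE}. For $i<J$ it gives
$\mu_i\int_0^Tx_i^2x_{i+1}\le3$, and then $\mu_i\int_0^Tx_i^2|x_{i+1}|\le5$ by
the lower bound on $x_{i+1}$. Now we integrate the equation for $x_{i+1}$:
\[
\mu_i\int_0^Tx_i^2\le C+\mu_{i+1}\int_0^T|x_{i+1}x_{i+2}|
+\beta_{i+1}\int_0^T|x_{i+1}| .
\]
By the Cauchy-Schwarz inequality, the second term on the right is at most
$(5\mu_{i+1}\int_0^T|x_{i+2}|)^{1/2}\le C\sqrt{T\mu_{i+1}}$. The third is at most
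$C\sqrt{T\beta_{i+1}}$ by~\eqref{eq:odeE}.
\end{proof}

\section{Construction of the domain}\label{sec:dom}

Fix $T\ge1$ and a large integer $N$. For $n\ge1$ we set
\[
R_n=(N+n)^{-100},\qquad a_n=R_n^{5/2},\qquad\lambda_n=n^8,\qquad\nu_n=nT^{-2},
\]
and $\lambda_0=0$. We also define $\kappa_n>0$ by
\[
\kappa_n^{-2}=\frac{8\pi}{15}\Big(R_{n-1}^3+\frac32R_n^3\Big),
\]
omitting $R_{n-1}^3$ if $n=1$. Thus $\kappa_n\simeq R_n^{-3/2}$. Consecutive
radii are almost equal, and in estimates near the index $n$ we write $R,a$ for
$R_n,a_n$. Except in Proposition~\ref{prop:lwp}, the constants $C$ do not depend
on $n,T,N$, provided that $N$ exceeds an absolute constant.

Let $\ax_n=(1,0,0)$ for $n$ odd, $\ax_n=(0,1,0)$ for $n$ even, and
$\mathbf k=(0,0,1)$. Let $\chi$ be a smooth function with values in $[0,1]$,
equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. We build two \emph{necklaces}
$\Omega^+$ and $\Omega^-$, and omit the sign when it does not matter.

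\subsection{Beads}
A necklace is made of beads $S_1,G_1,S_2,G_2,\dots$, taken in this order. We
call the $S_n$ \emph{shafts} and the $G_n$ \emph{gates}. A bead $B$ of index $n$
has a center $c_B$ and radius $R_B=R_n$. With $y=x-c_B$, it is at first the
ellipsoid where
\[
\psi_B(x)=\frac{R_B^2-|y|^2+y\cdot A_By}{2R_B}
\]
is positive. For the shafts we take $A_{S_n}=-3\,\ax_n\otimes\ax_n$, so that
$S_n$ is an oblate spheroid with axis $\ax_n$. For the gate $G_n$ we put
$(i,j)=(n,n+1)$ in $\Omega^+$ and $(i,j)=(n+1,n)$ in $\Omega^-$, and we take
\begin{equation}\label{eq:gate}
A_{G_n}=-s_n(\ax_i\otimes\mathbf b+\mathbf b\otimes\ax_i),\qquad
\mathbf b=\ax_i\times\ax_j,\qquad
s_n=\frac{15\,\lambda_n}{4\pi R_n^2\kappa_i^2\kappa_j}.
\end{equation}
We have $s_n\simeq\lambda_nR_n^{5/2}$, so $s_n\le R_n^2$ and the gates are almost
balls.

Two consecutive beads $B,B'$ are placed so that
\[
c_{B'}=c_B+(R_B+R_{B'}+2\delta)\,\mathbf t,\qquad
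\mathbf t=\ax_{n+1}\ \text{ if one of them is }S_n .
\]
The number $\delta\in(0,R^4)$ depends on the pair and is chosen below. The
centers form a planar staircase and converge to a point, the \emph{tip}.
Non-consecutive beads have disjoint closures.

The points $c_B+R_B\mathbf t$ and $c_{B'}-R_{B'}\mathbf t$ lie on the two
ellipsoids, and we call them \emph{poles}. We flatten the beads there. Let $q$ be
a pole of $B$, and let $a=a_n$, where $n$ is the smaller index of the pair. Let
$\ell$ be the affine function that vanishes at $q$ and has as gradient the unit
vector pointing from $q$ to $c_B$. Since $s_n\ll a/R$, we have
\[
|\nabla^k(\psi_B-\ell)|\le Ca^{2-k}R^{-1}\quad\text{for }|x-q|\le5a,\ k=0,1,2,
\]
and $\psi_B\le\ell$ for $|x-q|\ge4a$. We replace $\psi_B$ by
$\psi_B+\chi(|x-q|/a)(\ell-\psi_B)$. We do the same at the \emph{port}
$q=c_{S_1}-\frac12R_1\ax_1$ of $S_1$, with $a=a_1$ and $\ell=2\ax_1\cdot(x-q)$.
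The new functions $\tilde\psi_B$ satisfy $|\nabla^2\tilde\psi_B|\le C/R$. The new
beads $\{\tilde\psi_B>0\}$ are smooth, have disjoint closures, and have a flat
facet of radius $4a$ at each pole and at the port.

\subsection{Necks}
Let $m$ be the midpoint of two facing poles. We use coordinates $(x',z)$
centered at $m$, with $z$ parallel to $\mathbf t$ and increasing toward the
shaft. In the ball $|x-m|<3a$ the two beads are separated by the plate
$|z|\le\delta$. We open in this plate the hole $|x'|<a$. Then we round the edge
of the plate, within distance $2\delta$ of the circle $\gamma=\{z=0,|x'|=a\}$,
using a fixed smooth convex profile dilated by $\delta$ and having its vertex on
$\gamma$.

A uniform flow parallel to the plate can pass over this hole with almost no
dissipation, because a curve has zero capacity. To see this, let
$\varrho=\operatorname{dist}(x,\gamma)$ and $\sigma\ll a$. Let $\Lambda(\varrho)$
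be a smooth cutoff, equal to $0$ for $\varrho\le\sigma$ and to $1$ for
$\varrho\ge a/2$, with
\[
\varrho|\Lambda'|+\varrho^2|\Lambda''|\le C/\log(a/\sigma).
\]
Let $\theta(x)$ be smooth, equal to $0$ near the disc
$\{z=0,|x'|\le a-\sigma/2\}$ and to $1$ at distance at least $\sigma/4$ from it.
For $\delta<\sigma/4$ we put
\[
\Psi^\sharp=\Lambda(\varrho)\big(z-\delta\,\theta(x)\operatorname{sgn}z\big).
\]
This function is smooth in the fluid region and vanishes on the wall. For
$2a\le|x-m|<3a$ it equals $\tilde\psi_B$ in the shaft and $-\tilde\psi_B$ in the
gate. We have $|\nabla^2(z\Lambda)|\le C/(\varrho\log(a/\sigma))$ on
$\{\sigma<\varrho<a/2\}$, and $\nabla^2(z\Lambda)=0$ elsewhere. Hence
\[
\int|\nabla^2(z\Lambda)|^2\,dx\le\frac{Ca}{\log(a/\sigma)} .
\]
Choosing first $\sigma$ and then $\delta$ small enough, we obtain
\begin{equation}\label{eq:neck}
|\nabla\Psi^\sharp|\le C,\qquad
\int_{\Omega\cap\{|x-m|<3a\}}|\nabla^2\Psi^\sharp|^2\,dx\le a^3R^{-2}.
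\end{equation}

\subsection{Brakes, and the set $\Omega$}
From each shaft $S_n$ we remove the closed ball with center and radius
\[
o_n=c_{S_n}+\tfrac12R_n\mathbf k,\qquad b_n=\frac{\nu_n}{\pi\kappa_n^2}\ll a_n .
\]
These small obstacles make the embedding $V\subset H$ compact. The necklace is
now complete.

The discs $\{z=0,|x'|<a\}$ divide the necklace into \emph{cells}, which we denote
by the same letters as the beads. The cells are John domains with a common
constant. Indeed, from a point in a half neck one moves toward the bead and
toward the axis of the neck at equal speeds, for a length comparable to $a$, and
then toward the center. From a point near an obstacle one first moves radially
away from it.

We translate both necklaces so that their tips are at the origin. They then lie
in $\{x_1+x_2<0\}$. We rotate $\Omega^-$ by the angle $\pi$ about the $x_3$-axis,
and move along with it all the fields defined below. There are two cases.
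\begin{itemize}
\item For Theorem~\ref{teo:main}, $\Omega$ is the union of $\Omega^+$, $\Omega^-$
and a tube that joins the two ports. The tube is glued smoothly within distance
$a_1$ of each port and otherwise stays away from the necklaces. The set
$\mathcal P$ is the origin.
\item For Theorem~\ref{teo:gal}, we translate $\Omega^-$ far from $\Omega^+$ and
put $\Omega=\Omega^+\cup\Omega^-$. The set $\mathcal P$ consists of the two tips.
\end{itemize}
Everything that follows holds in both cases.

\subsection{Rotating modes}
The $n$-th mode lives on the cells $G_{n-1},S_n,G_n$; for $n=1$ the first one is
absent. Its idealized form is the piecewise rigid field
\[
\Phi_n^\circ=\kappa_n\,\ax_n\times y/R_B\ \text{ on }S_n,\qquad
\Phi_n^\circ=-\kappa_n\,\ax_n\times y/R_B\ \text{ on }G_{n-1}\text{ and }G_n,
\]
extended by zero. To correct it, let $\Psi_n=\tilde\psi_B$ on $S_n$ and
$\Psi_n=-\tilde\psi_B$ on the two gates, except that $\Psi_n=\Psi^\sharp$ within
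distance $2a$ of the midpoints of the necks of $S_n$. The field
$\kappa_n\nabla\Psi_n\times\ax_n$ is divergence-free. It is tangent to the walls
of the beads and of the necks of $S_n$, because $\Psi_n$ vanishes there.

The other pole of each of the two gates lies in the direction $\pm\ax_n$ from the
center. Near this pole $\nabla\tilde\psi_B$ is parallel to $\ax_n$, so the field
vanishes identically. The same is true at the port when $n=1$. Therefore the
field extends smoothly by zero to $\Omega$. Away from the poles and the port it
equals $\pm\kappa_n\ax_n\times(I-A_B)y/R_B$, and on the shaft this is
$\Phi_n^\circ$.

It remains to make the field tangent to the obstacle. Let
$U=\Phi_n^\circ(o_n)$, so that $|U|=\kappa_n/2$, and let $\eta=x-o_n$. We put
\[
w_n=-\frac{b_n}2\curl\Big(\chi\Big(\frac{|\eta|}{a_n}\Big)\frac{U\times\eta}{|\eta|}\Big),
\qquad \Phi_n=\kappa_n\nabla\Psi_n\times\ax_n+w_n .
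\]
For $|\eta|\le4a_n$, the field $w_n$ is the Stokeslet
\[
-\frac{b_n}2\Big(\frac U{|\eta|}+\frac{(U\cdot\eta)\eta}{|\eta|^3}\Big)
\]
generated by the point force $-4\pi b_nU$. On the sphere $|\eta|=b_n$ its normal
component is $-U\cdot\nn$, and its traction is normal. Hence $\Phi_n$ is a smooth
element of $V_c$.

We multiply the pressure of the Stokeslet by the same cutoff and call the result
$\pi_n$. The distribution $-\Delta w_n+\nabla\pi_n$ on $\R^3$ is the sum of the
point force and a smooth function $g_n$ supported in $\{4a_n\le|\eta|\le5a_n\}$,
and its total integral is zero. Integrating by parts, we obtain for all $u\in V$
\begin{equation}\label{eq:brake}
2(\D u,\D w_n)=(u,g_n),\qquad\int g_n\,dx=4\pi b_nU,\qquad
|g_n|\le Cb_n\kappa_na^{-3}.
\end{equation}
Note also that $4\pi b_n|U|^2=\nu_n$ and $\|\D w_n\|_2^2\le C\nu_n$.

We collect the other properties of the modes. We have $|\Phi_n|\le C\kappa_n$.
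Outside a bounded number of balls of radius $Ca$ we have
$|\Phi_n-\Phi_n^\circ|\le CR^2\kappa_n$. Each cell differs from its ideal ball or
spheroid by a set of volume at most $CR^5$. By the choice of $\kappa_n$, it
follows that
\begin{equation}\label{eq:gram}
\|\Phi_n-\Phi_n^\circ\|_2+\big|\|\Phi_n\|_2^2-1\big|+|(\Phi_n,\Phi_{n+1})|\le CR .
\end{equation}
All other pairs of modes have disjoint supports. Finally,
\begin{equation}\label{eq:strain}
\D\Phi_n=F_n+E_n+\D w_n .
\end{equation}
Here $F_n$ vanishes outside $G_{n-1}$ and $G_n$. On each of these gates it is the
constant, symmetric, traceless matrix defined by
\begin{equation}\label{eq:F}
\xi\cdot F_n\xi=\kappa_nR_B^{-1}\,\ax_n\cdot(A_B\xi\times\xi),\qquad\xi\in\R^3,
\end{equation}
so that $|F_n|\le C\lambda_n$. The term $E_n$ is supported in the cells of the
mode, within at most four balls of radius $Ca$. By~\eqref{eq:neck} and the bound
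on $\nabla^2\tilde\psi_B$,
\[
\|E_n\|_2\le C\kappa_na^{3/2}R^{-1}\le CR^{5/4}.
\]

\section{Some estimates independent of the cell}\label{sec:est}

For $u\in V$ and a given necklace, we write $X_n=(u,\Phi_n)$. We denote by $h_n$
and $d_n$ the $L^2$ norms of $u$ and of $\D u$ on the union of the cells whose
index differs from $n$ by at most two. The first lemma says that a field with
moderate dissipation is essentially a combination of the modes.

\begin{lemma}\label{lem:rigid}
Let $u\in V$ and $u'=u-\sum_kX_k\Phi_k^\circ$. If $B$ is a cell of the $n$-th
mode and $\mathcal B$ is a ball of radius $Ca$, then
\begin{align}
\|u'\|_{L^2(B)}&\le C(R^{1/4}d_n+Rh_n),\label{eq:r1}\\
\|u'\|_{L^6(B\cap\mathcal B)}+\sqrt{\nu_n}\,|X_n|&\le C(d_n+h_n).\label{eq:r2}
\end{align}
\end{lemma}

\begin{proof}
We write $d,h$ for $d_n,h_n$.

\emph{The cells.} Lemma~\ref{lem:korn} gives in each cell $B$ a rigid motion
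$r=t+\xi_B\times y/R_B$. Let $\Sigma$ be the surface of the ellipsoid, deprived of
the balls of radius $R/10$ centered where the coordinate axes through $c_B$ meet
it. On $\Sigma$ we have $u\cdot\nn=0$, so the trace inequality gives
\[
\int_\Sigma|r\cdot\nn|^2\,dS\le\int_\Sigma|u-r|^2\,dS\le CRd^2 .
\]
The set $\Sigma$ is invariant under $y\mapsto-y$. Under this map $t\cdot\nn$ is
odd and $(\xi_B\times y)\cdot\nn$ is even, so each of the two satisfies the same
bound. The first bound gives $|t|\le CR^{-1/2}d$. Therefore
$r_B=\xi_B\times y/R_B$ satisfies
\begin{equation}\label{eq:rB}
\|u-r_B\|_{L^6(B)}+\|\nabla(u-r_B)\|_{L^2(B)}\le Cd,\qquad
|\xi_B|\le C(R^{-3/2}h+R^{-1/2}d).
\end{equation}
On a shaft $S_k$ the normal $\nn$ is parallel to $y+3(y\cdot\ax_k)\ax_k$, and the
second bound gives $|\xi_{S_k}\times\ax_k|\le CR^{-1/2}d$. We put
$U_k=\xi_{S_k}\cdot\ax_k$.

\emph{The necks.} The ball $|x-m|<a/2$ is contained in $\Omega$, and its two
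halves lie in consecutive cells $B,B'$. Lemma~\ref{lem:korn} gives a rigid motion
$r_0$ in this ball. By~\eqref{eq:rB}, $r_0-r_B$ and $r_0-r_{B'}$ have $L^6$ norm
at most $Cd$ on the respective halves. Since they are affine, we get
$|r_B(m)-r_{B'}(m)|\le Ca^{-1/2}d$. Using $\delta\le R^4$, we deduce
\[
|(\xi_B+\xi_{B'})\times\mathbf t|\le C(a^{-1/2}d+R^{3/2}h).
\]
For the two necks of $G_k$ we have $\mathbf t=\ax_{k+1}$ and $\mathbf t=\ax_k$.
Together they control all three components of $\xi_{G_k}$, and we find
\begin{equation}\label{eq:xi}
|\xi_{S_k}-U_k\ax_k|+|\xi_{G_k}+U_k\ax_k+U_{k+1}\ax_{k+1}|
\le C(R^{-5/4}d+R^{3/2}h).
\end{equation}
Thus $u$ differs from $\sum_k\kappa_k^{-1}U_k\Phi_k^\circ$ by at most
$C(R^{1/4}d+Rh)$ in $L^2$ on each cell considered. Taking the scalar product with
$\Phi_k$ and using~\eqref{eq:gram} and~\eqref{eq:rB}, we obtain
\begin{equation}\label{eq:XU}
|X_k-\kappa_k^{-1}U_k|\le C(R^{1/4}d+Rh)\qquad\text{for }|k-n|\le1 .
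\end{equation}
By~\eqref{eq:xi} and~\eqref{eq:XU}, on $B$ the field $u'$ is the sum of $u-r_B$
and a rigid motion bounded by $C(R^{-5/4}d+R^{-1/2}h)$. Since $a^{1/2}=R^{5/4}$,
this proves~\eqref{eq:r1} and the bound on $u'$ in~\eqref{eq:r2}.

\emph{The obstacle.} On the sphere $|x-o_n|=b_n$ we have $u\cdot\nn=0$ and
$r_{S_n}\cdot\nn=r_{S_n}(o_n)\cdot\nn$. The trace inequality in the shell
$b_n<|x-o_n|<2b_n$ and~\eqref{eq:rB} give
$b_n^2|r_{S_n}(o_n)|^2\le Cb_nd^2$. Since
$2|r_{S_n}(o_n)|=|\xi_{S_n}\times\mathbf k|\ge|U_n|$, we get
$\sqrt{\nu_n}\,\kappa_n^{-1}|U_n|\le Cd$. We conclude by~\eqref{eq:XU}.
\end{proof}

We can now identify the dyadic model. Let
\[
\K_n^+=\lambda_{n-1}(X_{n-1}^+)^2-\lambda_nX_n^+X_{n+1}^+,\qquad
\K_n^-=\lambda_n(X_{n+1}^-)^2-\lambda_{n-1}X_n^-X_{n-1}^- .
\]
The first expression moves energy toward the tip of $\Omega^+$, and the second
moves it away from the tip of $\Omega^-$.

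\begin{proposition}\label{prop:red}
For every $u\in V$ with $\|u\|_2\le2$, and in both necklaces,
\[
\Big|\int_\Omega u\otimes u:\D\Phi_n\,dx-\K_n\Big|
+\big|2(\D u,\D\Phi_n)-\nu_nX_n\big|\le Cn^8R_n^{1/4}\big(1+\|\D u\|_2^2\big).
\]
\end{proposition}

\begin{proof}
We use~\eqref{eq:strain}, write $d=\|\D u\|_2$, and note that $|X_k|\le C$. If
$B$ and $\mathcal B$ are as in Lemma~\ref{lem:rigid}, then~\eqref{eq:r2} gives
\[
\|u\|_{L^4(B\cap\mathcal B)}^2\le Ca^{1/2}(1+d)^2+Ca^{3/2}R^{-3}
\le CR^{3/4}(1+d^2).
\]
Hence $E_n+\D w_n$ contributes at most $C\sqrt n\,R^{3/4}(1+d^2)$ to the
nonlinear term.

Consider now a gate $B=G_k$, where $k\in\{n-1,n\}$, with the pair $(i,j)$
of~\eqref{eq:gate}. There we have
\[
u=\xi\times y/R_B+u',\qquad\xi=-\kappa_iX_i\ax_i-\kappa_jX_j\ax_j .
\]
In $\int_Bu\otimes u:F_n$ we drop $u'$ and replace $B$ by the ball $|y|<R_B$.
By~\eqref{eq:r1} the error is at most $C\lambda_nR^{1/4}(1+d)$. Since
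\[
\int_{|y|<R}(\xi\times y)\otimes(\xi\times y)\,dy
=\frac{4\pi}{15}R^5\big(|\xi|^2I-\xi\otimes\xi\big),
\]
formula~\eqref{eq:F} shows that what remains is
$-\frac{4\pi}{15}R_B^2\kappa_n\,\ax_n\cdot(A_B\xi\times\xi)$.
By~\eqref{eq:gate},
\[
A_B\xi\times\xi=-s_k\kappa_iX_i\,(\kappa_iX_i\ax_j-\kappa_jX_j\ax_i).
\]
By the choice of $s_k$, the gate therefore contributes $\lambda_kX_i^2$ if $n=j$,
and $-\lambda_kX_iX_j$ if $n=i$. The sum of the contributions is $\K_n$.

For the viscous term we have
$|(\D u,F_n+E_n)|\le C(\lambda_nR^{3/2}+R^{5/4})d$. On $S_n$ we have
$u=X_n\Phi_n^\circ+u'$, so~\eqref{eq:brake} gives
\[
2(\D u,\D w_n)=X_n(\Phi_n^\circ,g_n)+(u',g_n).
\]
On the support of $g_n$ we have $|\Phi_n^\circ-U|\le C\kappa_na/R$. Hence
$(\Phi_n^\circ,g_n)=\nu_n(1+O(a/R))$. Finally,
\[
\|g_n\|_{6/5}\le Cb_n\kappa_na^{-1/2}\le C\nu_nR^{1/4},
\]
and so $|(u',g_n)|\le C\nu_nR^{1/4}(1+d)$ by~\eqref{eq:r2}.
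\end{proof}

The rest of this section shows that the singular point does not spoil the usual
functional setting. Let $\mathbf 1_n$ be the characteristic function of the cells
of index at least $n$ in a given necklace.

\begin{lemma}\label{lem:cut}
For each necklace and each $n\ge2$ there is a linear map $Q_n:V\to V$ such that
$Q_nu=\mathbf 1_nu$ outside $G_{n-1}\cup S_n$ and
\begin{equation}\label{eq:cut}
\|Q_nu-\mathbf 1_nu\|_2\le Ch_n,\qquad
\|\D Q_nu-\mathbf 1_n\D u\|_2\le C(d_n+h_n).
\end{equation}
Moreover, $V_c$ is dense in $V$, and $V$ is compactly embedded in $H$.
\end{lemma}

\begin{proof}
Let $q$ be the pole of $S_n$ that faces $G_{n-1}$, and consider the half shell
$\mathcal O=S_n\cap\{2a<|x-q|<3a\}$. Its shape does not depend on $n$, and it
disconnects the necklace. Let $\zeta_n$ be a smooth function equal to $1$ between
$\mathcal O$ and the tip, equal to $0$ on the other side of $\mathcal O$, and with
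$|\nabla\zeta_n|\le C/a$. For $v\in V$ the flux $\int v\cdot\nabla\zeta_n\,dx$ does
not depend on $n$ and is bounded by $Ca_n^{1/2}\|v\|_2$. Hence it is zero.

Let $v=u-X_n\Phi_n$. The Bogovski\u\i\ operator on $\mathcal O$
(see~\cite[Sec.~III.3]{Gal}) gives $\varphi\in H^1_0(\mathcal O)$, depending
linearly on $v$, with $\dive\varphi=v\cdot\nabla\zeta_n$ and
\[
a^{-1}\|\varphi\|_2+\|\nabla\varphi\|_2\le Ca^{-1}\|v\|_{L^2(\mathcal O)} .
\]
We put $Q_nu=X_n\Phi_n+\zeta_nv-\varphi$. The first bound in~\eqref{eq:cut} is
immediate. On $\mathcal O$ we have $|\Phi_n-\Phi_n^\circ|\le C\kappa_na/R$,
so~\eqref{eq:r2} gives
\[
a^{-1}\|v\|_{L^2(\mathcal O)}\le C\|v\|_{L^6(\mathcal O)}\le C(d_n+h_n).
\]
By~\eqref{eq:strain} and~\eqref{eq:r2} we also have
$|X_n|\,\|\D\Phi_n\|_2\le C(\sqrt{\nu_n}+R)|X_n|\le C(d_n+h_n)$. This proves the
second bound.

The fields $u-Q_n^+u-Q_n^-u$ belong to $V_c$ and converge to $u$ in $V$. By
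Lemma~\ref{lem:rigid}, the $L^2$ norm of $u$ on the cells of index at least $n$ is
at most $C(\nu_n^{-1/2}+R_n^{1/4})\|u\|_V$. On the rest of $\Omega$ we use Korn's
inequality and Rellich's theorem, and compactness follows.
\end{proof}

Let $\omega=\omega_n=(1+n/L)^{600}$ on the cells of index $n$, and
$\omega=\omega_1$ on the tube, where $L$ is a large constant. We put
\[
|u|_\omega^2=\int_\Omega\omega|u|^2\,dx,\qquad
\|u\|_\omega^2=\int_\Omega\omega\big(|u|^2+2|\D u|^2\big)\,dx,
\]
and we define in the same way the norms with weight $1/\omega$. Let $V_\omega$ be
the space of the $u\in V$ with $\|u\|_\omega<\infty$. By Lemma~\ref{lem:cut},
$V_c$ is dense in $V_\omega$.

\begin{proposition}\label{prop:lwp}
We have $V_\omega\subset H^1(\Omega)$, and $e^{-t\mathcal A}$ is bounded on
$V_\omega$, locally uniformly in $t\ge0$. For every $u_0\in V_\omega$ there are
$T_0>0$ and a weak solution $u\in L^\infty(0,T_0;V_\omega)$ with datum $u_0$ and
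with $\E$ constant. Every Leray-Hopf solution with datum $u_0$ equals $u$ on
$[0,T_0]$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $\Omega$. By Lemma~\ref{lem:korn}, on a
cell $B$ of index $n$ we have
\[
\|v\|_{L^6(B)}+\|\nabla v\|_{L^2(B)}
\le CR_n^{-1}\big(\|v\|_{L^2(B)}+\|\D v\|_{L^2(B)}\big).
\]
The tube together with the two first shafts is treated as one more cell. Since
$R_n^{-3}\le C\omega_n^{1/2}$, we get $V_\omega\subset H^1(\Omega)$. H\"older's
inequality on each cell and summation also give
\begin{align}
\Big|\int_\Omega(u\cdot\nabla)\,v\cdot\varphi\,dx\Big|
&\le C\|u\|_\omega\|v\|_\omega\,|\varphi|_{1/\omega}^{1/2}\|\varphi\|_{1/\omega}^{1/2},
\label{eq:t1}\\
\int_\Omega|w|^2|\D u|\,dx&\le C\|u\|_\omega\|w\|_2^{1/2}\|w\|_V^{3/2}.\label{eq:t2}
\end{align}

\emph{The linear problem.} Define
\[
\mathcal Wu=\omega_1u+\sum_\pm\sum_{n\ge2}(\omega_n-\omega_{n-1})Q_n^\pm u .
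\]
Since $\omega_n-\omega_{n-1}\le CL^{-1}\omega_n$, estimate~\eqref{eq:cut} gives
\[
|\mathcal Wu-\omega u|_{1/\omega}\le CL^{-1}|u|_\omega,\qquad
|\D\mathcal Wu-\omega\D u|_{1/\omega}\le CL^{-1}\|u\|_\omega ,
\]
with $C$ independent of $L$. Let $\zeta\ne0$ with $|\arg\zeta|\le3\pi/4$, and let
$u\in V$ solve $(\zeta+1+\mathcal A)u=f\in V'$. We test with $\mathcal Wu$. For
$\alpha,\beta\ge0$ we have $|\zeta\alpha+\beta|\ge c(|\zeta|\alpha+\beta)$, so for
$L$ large the error terms are absorbed and
\begin{equation}\label{eq:res}
|\zeta|\,|u|_\omega^2+\|u\|_\omega^2\le C|\langle f,\mathcal Wu\rangle| .
\end{equation}
To justify this, one first replaces $\omega$ by $\min\{\omega,k\}$, and lets
$k\to\infty$ in the resulting bounds, which are the following.

If $f=u_0\in V_\omega$, we apply~\eqref{eq:res} to $\zeta u-u_0$, which solves the
same equation with right-hand side $-(1+\mathcal A)u_0$. We get
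$\|u\|_\omega\le C|\zeta|^{-1}\|u_0\|_\omega$. If $f$ is the functional
$(v\cdot\nabla)\,w$, then~\eqref{eq:t1} and~\eqref{eq:res} give
$\|u\|_\omega\le C|\zeta|^{-1/4}\|v\|_\omega\|w\|_\omega$. The representation of the
semigroup by a contour integral now yields
\[
\|e^{-t\mathcal A}u_0\|_\omega\le Ce^t\|u_0\|_\omega,\qquad
\|e^{-t\mathcal A}(v\cdot\nabla)\,w\|_\omega\le Ce^tt^{-3/4}\|v\|_\omega\|w\|_\omega .
\]

\emph{Existence.} The kernel $t^{-3/4}$ is integrable. Hence, for $T_0$ small,
Duhamel's formula defines a contraction on a ball of $L^\infty(0,T_0;V_\omega)$.
Its fixed point $u$ is a weak solution with $\partial_tu\in L^\infty(0,T_0;V')$.
By~\eqref{eq:t1} and density, we have $\int(u\cdot\nabla)\,u\cdot u\,dx=0$. So
$\E$ is constant.

\emph{Uniqueness.} We follow Serrin~\cite{Ser}. Let $v$ be a Leray-Hopf solution
with the same datum, and let $w=v-u$. By~\eqref{eq:t2} and density, the weak
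formulation for $v$ extends to test functions in $V_\omega$. The one for $u$
extends to test functions in $V$. After mollification in time, we can thus test
each equation with the other solution. Combining the results with the two energy
relations, we obtain
\[
\frac12\|w(t)\|_2^2+2\int_0^t\|\D w\|_2^2\,ds
\le-\int_0^t\!\!\int_\Omega w\otimes w:\D u\,dx\,ds .
\]
Now~\eqref{eq:t2}, Young's inequality and Gronwall's lemma give $w=0$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We take $u_0=\Phi_1^+$. Lemma~\ref{lem:cut} shows that $\mathcal A$ has compact
resolvent and that Lemma~\ref{lem:hopf} applies. Assertion~1) of
Theorem~\ref{teo:main} is contained in Proposition~\ref{prop:lwp}. For the other
assertions we choose $T$ to be a large absolute constant, and then $N$ large in
terms of $T$.

\subsection{Reduction to finite chains}
Let $u$ be a Leray-Hopf solution or a Galerkin approximation with
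$\|u(0)\|_2\le1.1$. Then $\int_0^T\|\D u\|_2^2\,dt\le1$. By~\eqref{eq:gram}, we
also have $\sum_{\pm,n}(X_n^\pm)^2\le2$. Whenever $\Phi_n$ is an admissible test
function, Proposition~\ref{prop:red} gives
\begin{equation}\label{eq:X}
\dot X_n=\K_n-\nu_nX_n+f_n,\qquad\int_0^T|f_n|\,dt\le CTn^8R_n^{1/4}.
\end{equation}
Note that $n^8R_n^{1/4}\le N^{-5}n^{-12}$. We take $N$ so large that all the
errors of size $CTn^8R_n^{1/4}$ that occur in this section add up to at most
$\epsilon_n/2$, where
\[
\epsilon_n=T^{-2}n^{-12}.
\]

We shall apply Lemma~\ref{lem:ode} to several chains. In each of them, $x_i$ is an
amplitude with some index $n=n(i)$. Consecutive indices differ by one, and each
index occurs at most twice. Moreover $\beta_i=\nu_n$, and $\mu_i\simeq n^8$ for
$i<J$. We take $\e_i=\epsilon_n$, except once when we take $\e_i=4\epsilon_n$. For
$T$ large, the smallness conditions of the lemma hold. Then~\eqref{eq:odeI} gives
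$\int_0^Tx_i^2\le CT^{1/2}n^{-4}$ for $i<J$. Together with~\eqref{eq:odeE}, this
yields
\begin{gather}
\frac1T\sum_{i<J}\int_0^Tx_i^2\,dt\le CT^{-1/2},\qquad
\sum_{i<J}\beta_i\int_0^Tx_i^2\,dt\le CT^{-3/2},\label{eq:c1}\\
\frac12|x(t)|^2+\sum_{i\le J}\beta_i\int_0^tx_i^2\,ds=\frac12|x(0)|^2+O(T^{-2}).
\label{eq:c2}
\end{gather}
Thus almost all the energy reaches the last element of the chain.

In particular, suppose that $x_J=X_1^-$ and $|x(0)|\ge1/3$. Then
$\beta_J=T^{-2}$, so~\eqref{eq:c1} and~\eqref{eq:c2} give a time $t$ at which
$x_J(t)^2\ge|x(0)|^2-CT^{-1/2}$. Since $x_J\ge-3\e_J$, the value $x_J(t)$ is
positive. From $\dot x_J\ge-2T^{-2}-|f_J|$ we conclude that
\begin{equation}\label{eq:c3}
X_1^-(T)\ge|x(0)|-CT^{-1/2}.
\end{equation}

\subsection{Blow-up}
Suppose that a Leray-Hopf solution with datum $u_0$ belongs to
$L^1(0,T;L^3(\Omega))$. Since $\|\Phi_J\|_{3/2}\le CR_J^{1/2}$, we have
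\[
\int_0^T|X_J^+|\,dt\le CR_J^{1/2}\int_0^T\|u\|_3\,dt .
\]
For $J$ large, the term $\lambda_JX_J^+X_{J+1}^+$ therefore has norm at most
$\epsilon_J/2$ in $L^1(0,T)$, and we include it in $f_J$. We also have
$(1+\nu_J)\int_0^T(X_J^+)^2\,dt\to0$ as $J\to\infty$.

We apply Lemma~\ref{lem:ode} to the chain $(X_1^+,\dots,X_J^+)$.
By~\eqref{eq:gram}, its initial values satisfy $X_n^+(0)\ge-\epsilon_n/2$ and
$X_1^+(0)\ge1/2$. As $J\to\infty$, the mean of $|x|^2$ over $(0,T)$ is at most
$CT^{-1/2}+o(1)$ by~\eqref{eq:c1}. By~\eqref{eq:c2} it is at least
$\frac14-CT^{-3/2}-o(1)$. For $T$ large this is a contradiction, and assertion~2)
is proved.

\begin{remark}\label{rem:stable}
We have only used that $\|u(0)\|_2\le1.1$, $X_1^+(0)\ge1/2$ and
$X_n^+(0)\ge-\epsilon_n$. These conditions hold in a neighborhood of $u_0$ in
$V_\omega$. Hence assertions~1) and~2) hold for an open set of data.
\end{remark}

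\subsection{Two Galerkin bases}
Choose a sequence $(\varphi_i)$ in $V_c$ with the following property: for each
$k$, those $\varphi_i$ that vanish on the cells of index greater than $k$ are
dense among all elements of $V$ that vanish there. Let $W_M$ be spanned by those
$\varphi_i$, with $i\le M$, that vanish on the cells of index at least $M-2$. For
$M\ge4$ we set
\begin{align*}
V_M^1&=W_M+\operatorname{span}\{\Phi_n^\pm:\ n\le M\},\\
V_M^2&=W_M+\operatorname{span}\{\Phi_n^\pm:\ n<M\}+\R\,(\Phi_M^++\Phi_M^-).
\end{align*}
Both sequences are increasing and have the approximation property required in
Section~\ref{sec:pre}.

On the cells of index at least $M-1$, an element $v$ of either space is a
combination of $\Phi_{M-1}^\pm$ and $\Phi_M^\pm$. Restricting to the shafts, we see
that the coefficients are bounded by $C\|v\|_2$. Hence~\eqref{eq:gram} gives
\begin{equation}\label{eq:last}
|X_{M+1}^\pm|\le CR_M\|v\|_2,\qquad\text{and}\qquad
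|X_M^+-X_M^-|\le CR_M\|v\|_2\ \text{ if }v\in V_M^2 .
\end{equation}

\subsection{Anomalous dissipation}
Let $u_M$ be the Galerkin approximation in $V_M^1$ with datum $u_0$, and let $u^1$
be a limit given by Lemma~\ref{lem:hopf}. By~\eqref{eq:X} and~\eqref{eq:last},
Lemma~\ref{lem:ode} applies to $x=(X_1^+,\dots,X_M^+)$.

Let $z_M=u_M-x_M\Phi_M^+$. We expand the squares and use~\eqref{eq:gram}. We also
use the viscous estimate of Proposition~\ref{prop:red}, for both $u_M$ and
$\Phi_M^+$. As $M\to\infty$ we find, uniformly in $t$,
\begin{align*}
\|z_M(t)\|_2^2&=\|u_M(t)\|_2^2-x_M(t)^2+o(1),\\
2\int_0^t\|\D z_M\|_2^2\,ds&=2\int_0^t\|\D u_M\|_2^2\,ds-\nu_M\int_0^tx_M^2\,ds+o(1).
\end{align*}
We now subtract~\eqref{eq:c2} from the energy equality for $u_M$. Since
$|x(0)|^2=\|u_0\|_2^2+O(R_1)$, we obtain for $M$ large
\[
\frac12\|z_M(t)\|_2^2+2\int_0^t\|\D z_M\|_2^2\,ds
=\sum_{i<M}\Big(\frac12x_i(t)^2+\nu_i\int_0^tx_i^2\,ds\Big)+O(T^{-2}).
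\]
By~\eqref{eq:c1}, the mean over $(0,T)$ of the right-hand side is at most
$CT^{-1/2}$. Outside any fixed neighborhood of $\mathcal P$ we have $z_M=u_M$ for
$M$ large. By lower semicontinuity and Fatou's lemma, the mean of the function
$\E$ of $u^1$ is also at most $CT^{-1/2}$. The strong energy inequality then gives
\begin{equation}\label{eq:anom}
\frac12\|u^1(t)\|_2^2+2\int_0^t\|\D u^1\|_2^2\,ds\le CT^{-1/2}
\qquad\text{for }T/2\le t\le T .
\end{equation}

For later use, we apply Lemma~\ref{lem:ode} also to the chain
$(X_M^-,\dots,X_1^-)$ of the same approximation, which starts from zero. In the
limit we get
\begin{equation}\label{eq:pos}
(u^1(T),\Phi_n^-)\ge-3\epsilon_n\qquad\text{for all }n .
\end{equation}

\subsection{Dependence on the basis}
Now let $u_M$ be the Galerkin approximation in $V_M^2$ with datum $u_0$, and let
$u^2$ be a limit. We put $Y=(X_M^++X_M^-)/\sqrt2$. By~\eqref{eq:last}, we have
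$X_M^\pm=Y/\sqrt2+O(R_M)$. Testing with $\Phi_M^++\Phi_M^-$, we get
\[
\dot Y=\frac{\lambda_{M-1}}{\sqrt2}(X_{M-1}^+)^2
-\frac{\lambda_{M-1}}2\,YX_{M-1}^--\nu_MY+f,\qquad\int_0^T|f|\,dt\le\epsilon_M .
\]
Thus
\[
x=(X_1^+,\dots,X_{M-1}^+,Y,X_{M-1}^-,\dots,X_1^-)
\]
is a single chain, whose coefficients $\mu_i$ are
\[
\lambda_1,\ \dots,\ \lambda_{M-2},\ \frac{\lambda_{M-1}}{\sqrt2},\
\frac{\lambda_{M-1}}2,\ \lambda_{M-2},\ \dots,\ \lambda_1 .
\]
We use~\eqref{eq:c3} and let $M\to\infty$ to obtain
\begin{equation}\label{eq:tele}
(u^2(T),\Phi_1^-)\ge1-CT^{-1/2}.
\end{equation}
Since $\|\Phi_1^\pm\|_2=1+O(R_1)$, assertion~3) follows from~\eqref{eq:anom}
and~\eqref{eq:tele} when $T$ is large.

\subsection{Creation of energy and failure of suitability}
Let $v_0$ be either $0$ or $u^1(T)$, and let $\Pi_M$ be the orthogonal projection
of $H$ onto $V_M^1$. Consider the Galerkin approximation in $V_M^1$ with datum
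\[
\Pi_Mv_0+\tfrac12\Phi_M^- .
\]
These data converge weakly to $v_0$, and their squared norms converge to
$\|v_0\|_2^2+\frac14$. By~\eqref{eq:pos}, Lemma~\ref{lem:ode} applies with
$\e_i=4\epsilon_n$ to the chain $x=(X_M^-,\dots,X_1^-)$, and
$|x(0)|\ge\frac12-CT^{-2}$. From Lemma~\ref{lem:hopf} and~\eqref{eq:c3} we obtain a
weak solution $v$ with datum $v_0$ such that
\begin{equation}\label{eq:create}
(v(T),\Phi_1^-)\ge\frac12-CT^{-1/2},\qquad
\frac12\|v(t)\|_2^2+2\int_0^t\|\D v\|_2^2\,ds\le\frac12\|v_0\|_2^2+\frac18 .
\end{equation}
The choice $v_0=0$ proves assertion~4).

Next take $v_0=u^1(T)$, and define $u=u^1$ on $[0,T]$ and $u(t)=v(t-T)$ on
$[T,2T]$. This is a weak solution with datum $u_0$. By~\eqref{eq:anom}
and~\eqref{eq:create}, it satisfies
\[
\E(t)\le\tfrac18+CT^{-1/2}\le\E(0)\qquad\text{for }T\le t\le2T,
\]
so it is a Leray-Hopf solution. On $[T/2,T]$ we have $\E\le CT^{-1/2}$. For $t$
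close to $2T$ we have $\E(t)\ge1/10$, by~\eqref{eq:create} and weak continuity.
Hence $\E$ is not essentially nonincreasing, and $u$ is not suitable up to the
boundary. This proves assertion~5) and completes the proof of
Theorem~\ref{teo:main}.\qed

\subsection{Proof of Theorem~\ref{teo:gal}}
Let $\Omega=\Omega^+\cup\Omega^-$ be the set with two components, and consider the
Galerkin limit $u^2$. It is a Leray-Hopf solution and satisfies the strong energy
inequality. As $t\to0$ it converges strongly in $H$ to $u_0$, which vanishes on
$\Omega^-$. If $u^2$ were suitable up to the boundary, its energy on $\Omega^-$
would be essentially nonincreasing. By weak continuity, $u^2$ would then vanish on
$\Omega^-$ at all times. This contradicts~\eqref{eq:tele}.\qed

\end{document}
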